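\documentclass[11pt,a4paper]{article}
\usepackage{theorem,amsmath,amssymb,times}
\theoremstyle{change}
\newtheorem{definition}{Definition:}[section]
\newtheorem{proposition}[definition]{Proposition:}
\newtheorem{theorem}[definition]{Theorem:}
\newtheorem{lemma}[definition]{Lemma:}
\newtheorem{corollary}[definition]{Corollary:}
\newenvironment{proof}{{\bf Proof:}}{\hspace*{\fill}$\Box$\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\AC}{\mathcal{A}}
\newcommand{\BC}{\mathcal{B}}
\newcommand{\MC}{\mathcal{M}}
\newcommand{\UC}{\mathcal{U}}
\newcommand{\rmD}{\mathrm{D}}
\newcommand{\rmd}{\,\mathrm{d}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{The entropy conjecture under arbitrarily small noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Shub's entropy conjecture asks whether the topological entropy of a map is at least the growth rate of its action on homology. This is true for $C^\infty$ maps and for random compositions of such maps. It is false for Lipschitz maps, and a $C^1$ counterexample has recently been announced. We prove the conjecture for i.i.d.\ compositions of Lipschitz maps of a closed manifold of any dimension, provided that the noise moves pairs of points in a nondegenerate way. An arbitrarily small smooth noise with finitely many parameters achieves this for every Lipschitz map. The proof shows that, for every invariant measure, the difference between the sum of the positive Lyapunov exponents and the fiber entropy equals the rate at which the state carries information about the future noise. As further consequences, Newhouse's semicontinuity theorem, the existence of measures of maximal entropy, Kozlovski's integral formula and Pesin's entropy formula all hold in the Lipschitz class under such noise.
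\end{abstract}

\section{Introduction}

In 1974, Shub \cite{Shub} conjectured that every $C^1$ map $f$ of a closed manifold $M$ satisfies
\begin{equation}\label{eq_shub}
  h_{\tp}(f)\geq\log\mathrm{sp}(f_*),
\end{equation}
where $\mathrm{sp}(f_*)$ is the spectral radius of the induced map on $H_*(M;\R)$. The first and the top homology group were treated by Manning \cite{Manning} and by Misiurewicz and Przytycki \cite{MP}. Yomdin \cite{Yomdin} proved \eqref{eq_shub} for $C^\infty$ maps, and Liao, Viana and Yang \cite{LVY} proved it for $C^1$ diffeomorphisms away from homoclinic tangencies. For Lipschitz maps there are elementary counterexamples. A noninvertible $C^1$ counterexample was announced in 2026 \cite{OpenAI}, while the case of diffeomorphisms is listed as open in \cite{WW}.

Yomdin's estimates have other well-known consequences for $C^\infty$ maps. Metric entropy is upper semicontinuous, so measures of maximal entropy exist \cite{Newhouse}, and topological entropy is the growth rate of an integral of the derivative \cite{Kozlovski}. In class $C^r$ with $r<\infty$, the estimates contain an error term of order $1/r$, and measures of maximal entropy need not exist \cite{Misiurewicz,Buzzi}. On surfaces, the $C^\infty$ conclusions survive if the entropy exceeds the error term \cite{Burguet,Zang}.

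This paper addresses the same questions for random compositions $\varphi_{n,u}=f_{u_{n-1}}\circ\cdots\circ f_{u_0}$, where the $u_t$ are independent and identically distributed. Kifer and Yomdin \cite{KY} extended Yomdin's theorem to random $C^\infty$ maps; for the semicontinuity of fiber entropy in that class, see \cite[App.~A]{BL}. These arguments make no use of the randomness, and in finite smoothness they leave the same error term. To our knowledge, it has remained open whether noise can replace smoothness, even for $C^r$ diffeomorphisms with large $r$. We show that it can, and that Lipschitz continuity is enough. A special case reads as follows.

\begin{theorem}\label{thm_intro}
Let $M\subset\R^q$ be a closed connected submanifold with nearest-point projection $\pi$, and let $f:M\to M$ be Lipschitz. For small $\ep>0$, put
\[
  f_{(b,B)}(x):=\pi(f(x)+b+Bx),
\]
with $(b,B)\in\R^q\times\R^{q\times q}$ uniformly distributed in $\{|b|\leq\ep,\ \|B\|\leq\ep\}$. Then almost every sequence of independent samples of these maps has topological entropy at least $\log\mathrm{sp}(f_*)$, and the random system has a measure of maximal entropy.
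\end{theorem}

The idea comes from control under communication constraints. Kawan \cite{Kawan} proved that the data rate needed to make a hyperbolic set of a control system invariant is at least the infimum of $\lambda^+(\mu)-h(\mu)$ over the invariant measures $\mu$. Here $\lambda^+$ is the sum of the positive Lyapunov exponents and $h$ is the entropy of the state given the inputs. His proof covers the confined states with Bowen-balls and bounds the volume of each ball by the inverse of the unstable determinant. We regard the noise as the input. An invariant measure then couples the state to the future inputs, as a controller would, and it does so at a certain information rate $R(\mu)$. We prove that
\begin{equation}\label{eq_identity}
  \lambda^+(\mu)-h(\mu)=R(\mu)\quad\text{for every invariant measure }\mu.
\end{equation}
In \cite{Kawan}, entropy is used to bound information. We go in the opposite direction: mutual information is lower semicontinuous for general reasons, so \eqref{eq_identity} prevents entropy from being lost in a limit. This is the task that Yomdin's theory performs for $C^\infty$ maps.

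\paragraph{Structure and contents of the paper}

Section \ref{sec_prelim} fixes notation. Section \ref{sec_random} states the two standing assumptions and introduces $R(\mu)$. Section \ref{sec_gap} proves \eqref{eq_identity}.

\paragraph{Subsection \ref{subsec_upper}:} A balance of information for a quantized state gives $h+R\leq\lambda^+$. It also shows that every invariant measure gives full mass to the points of differentiability, so that Lyapunov exponents make sense for Lipschitz maps.

\paragraph{Subsection \ref{subsec_volume}:} This is the main step. We prove a volume lemma for Bowen-balls without hyperbolicity, distortion estimates or invariant manifolds. It rests on a bound for a negative moment of the distance between two trajectories. The noise is needed only at a sparse set of times, and this allows us to transfer the bound to an arbitrary invariant measure.

\paragraph{Subsections \ref{subsec_converse} and \ref{subsec_optimal}:} The volume lemma yields $h+R\geq\lambda^+$. We deduce the semicontinuity of entropy, the existence of maximal measures and Pesin's formula.

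\medskip
Section \ref{sec_homology} proves the integral formula for topological entropy and the entropy conjecture. Section \ref{sec_example} derives Theorem \ref{thm_intro} and shows that a hypothesis on the noise is necessary. Section \ref{sec_open} lists open questions, and three standard lemmas are proved in the Appendix.

\paragraph{Remarks, interpretation and further directions}

Our results concern a fixed positive noise level. They do not decide \eqref{eq_shub} for a single diffeomorphism, because the entropy that we find may live at scales which shrink with the noise.

Besides the interpretation of $\lambda^+-h$ and the covering argument from \cite{Kawan}, we use the following earlier ideas:
\begin{itemize}
\item The counting in Subsection \ref{subsec_upper} is Ruelle's \cite{Ruelle}, and the balance is a form of the conservation law for directed information \cite{Massey}. Bounds on the dependence between state and noise in terms of Lyapunov exponents are known as invariance principles \cite{Ledrappier,Crauel,AV}. For entropy formulas for the closely related Furstenberg entropy of stationary measures, see \cite{BRH}.
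\item Negative moments of the two-point motion were studied by Baxendale and Stroock \cite{BS}, and Ledrappier and Young \cite{LY2} used a nondegeneracy condition on this motion in dimension theory. The integral estimate that produces singular values is Falconer's \cite{Falconer}.
\item Lower bounds for entropy via volumes of Bowen-balls go back to Ma\~n\'e \cite{Mane}. The comparison of homology with an integral of the derivative goes back to Sacksteder and Shub \cite{SS}.
\end{itemize}
To the best of our knowledge, the following results are new:
\begin{itemize}
\item The volume lemma and the identity \eqref{eq_identity} for Lipschitz maps (Theorems \ref{thm_volume} and \ref{thm_identity}).
\item The entropy conjecture, the integral formula and the semicontinuity of entropy for random maps below $C^\infty$ (Theorems \ref{thm_growth} and \ref{thm_shub}, Corollary \ref{cor_optimal}).
\item Pesin's formula for stationary measures of random Lipschitz maps. The theorems in \cite{LY1,Liu} need less of the noise, but assume $C^2$ maps.
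\item Convergence of $\lambda^+$ along every convergent sequence of measures whose entropies converge to that of the limit, in any dimension. For deterministic $C^\infty$ diffeomorphisms, such results are known on surfaces \cite{BCS} and under an entropy gap condition \cite{BLT}.
\end{itemize}

\section{Preliminaries}\label{sec_prelim}

\paragraph{Notation}

Throughout, $M$ is a closed connected Riemannian manifold of dimension $d\geq1$. Its distance $\rho$ is scaled so that $\rho\leq1$, and $\vol$ is the volume normalized to a probability measure. Logarithms are natural, and $[a;b)$ denotes an interval of integers. For a partition $\AC$, the element containing $x$ is $\AC(x)$.

Let $A$ be a linear map between $d$-dimensional Euclidean spaces with singular values $\sigma_1\geq\dots\geq\sigma_d$. For $k\in\{0,\dots,d\}$ we put
\[
  J_k(A):=\sigma_1\cdots\sigma_k,\qquad J^+(A):=\max_{0\leq k\leq d}J_k(A)=\prod_{i=1}^d\max\{1,\sigma_i\}.
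\]
These functions are submultiplicative. For $k-1<s<k$, let $J_s(A):=J_{k-1}(A)\sigma_k^{s-k+1}$. By \cite[Lem.~2.2]{Falconer}, for every non-integer $s\in(0,d)$ there is a constant $c(d,s)$ such that
\begin{equation}\label{eq_falconer}
  \int_{|e|\leq r}|Ae|^{-s}\rmd e\leq c(d,s)\,\frac{r^{d-s}}{J_s(A)}\quad\text{for all }r>0\text{ and all invertible }A.
\end{equation}

\paragraph{Some concepts from information theory}

For probability measures $\alpha\ll\beta$, let $D(\alpha\|\beta):=\int\log(\mathrm{d}\alpha/\mathrm{d}\beta)\rmd\alpha$; otherwise $D(\alpha\|\beta):=\infty$. The mutual information $I(X;Y)$ is the relative entropy of the law of $(X,Y)$ with respect to the product of its marginals, and $H$ denotes Shannon entropy. We use the chain rules for these quantities and the following facts, see \cite{DE,Gray}.
\begin{enumerate}
\item[(I1)] $\int\log W\rmd\alpha\leq D(\alpha\|\beta)+\log\int W\rmd\beta$ for every $W\geq0$ with $\log W\in L^1(\alpha)$. Moreover, $D(\alpha\|\beta)$ is the supremum of $\int g\rmd\alpha-\log\int e^g\rmd\beta$ over the bounded measurable $g$.
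\item[(I2)] $D$ does not increase when both measures are pushed forward by a measurable map. On a compact metric space, it is jointly lower semicontinuous in the weak$^*$ topology.
\item[(I3)] On a compact metric space, $\alpha_j\to\alpha$ and $\sup_jD(\alpha_j\|\beta)<\infty$ imply $\int g\rmd\alpha_j\to\int g\rmd\alpha$ for every bounded Borel function $g$.
\end{enumerate}
The last fact follows from Lusin's theorem, since the densities are uniformly integrable.

\section{Random Lipschitz maps}\label{sec_random}

\subsection{Setup}

Let $U$ be a compact metric space with a Borel probability measure $\nu$, and let $(v,x)\mapsto f_v(x)$ be a continuous map from $U\times M$ to $M$. We consider the system
\[
  x_{t+1}=f_{u_t}(x_t),\quad t\geq0,
\]
under the following assumptions, which are in force until the end of Section \ref{sec_homology}.
\begin{enumerate}
\item[(A1)] All maps $f_v$ are Lipschitz with a common constant $L\geq1$.
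\item[(A2)] There is $C_0$ such that for all $x\neq y$ and all Borel functions $g\geq0$ on $M\times M$,
\[
  \int g(f_v(x),f_v(y))\rmd\nu(v)\leq\frac{C_0}{\rho(x,y)^d}\int g\rmd(\vol\otimes\vol).
\]
\end{enumerate}
Roughly, (A2) says that the noise randomizes the position of a point, and randomizes the relative position of two points on the scale of their distance. The maps need not be invertible.

Let $\UC$ be the space of sequences $u=(u_t)_{t\geq0}$ in $U$, with the left shift $\theta$ and the product measure $P$ with factors $\nu$. The skew-product $\Phi(u,x):=(\theta u,f_{u_0}(x))$ is a continuous map of $\UC\times M$. We regard $u_t$ and $x_t=\varphi_{t,u}(x)$ as random variables on this space. Since $\varphi_{n,u}$ depends only on $w=u_{[0;n)}\in U^n$, we also write $\varphi_{n,w}$.

We denote by $\MC$ the set of $\Phi$-invariant Borel probability measures with marginal $P$ on $\UC$. It is nonempty, compact and convex. As $P$ is ergodic, almost all ergodic components of a measure in $\MC$ lie in $\MC$. The \emph{fiber entropy} of $\mu\in\MC$ is
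\[
  h(\mu):=\sup_{\AC}\lim_{n\to\infty}\frac1nH_\mu\bigl(\AC(x_0),\dots,\AC(x_{n-1})\,\big|\,u\bigr),
\]
where $\AC$ ranges over the finite Borel partitions of $M$. It equals the average of the fiber entropies of the ergodic components of $\mu$ \cite{LW}. The \emph{Bowen-balls} are the sets
\[
  B^{u,n}_\delta(x):=\{y\in M:\rho(\varphi_{t,u}(x),\varphi_{t,u}(y))\leq\delta\text{ for }0\leq t<n\}.
\]
If $S(u,n,\delta)$ is the least number of these balls that cover $M$, then
\[
  h_{\tp}:=\lim_{\delta\downarrow0}\limsup_{n\to\infty}\frac1n\log S(u,n,\delta)
\]
does not decrease when $u$ is replaced by $\theta u$, and hence is $P$-almost surely constant. The relativized variational principle \cite{LW} states that
\begin{equation}\label{eq_vp}
  h_{\tp}=\sup_{\mu\in\MC}h(\mu).
\end{equation}

We put $\rmD f_v(x):=0$ if $f_v$ is not differentiable at $x$, and define $\rmD\varphi_{n,u}(x)$ as the product $\rmD f_{u_{n-1}}(x_{n-1})\cdots\rmD f_{u_0}(x_0)$. This is a bounded Borel cocycle. For $\mu\in\MC$ and $0\leq k\leq d$, let
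\[
  \lambda_k(\mu):=\inf_{n\geq1}\frac1n\int\log J_k(\rmD\varphi_{n,u}(x))\rmd\mu,\qquad
  \lambda^+(\mu):=\inf_{n\geq1}\frac1n\int\log J^+(\rmD\varphi_{n,u}(x))\rmd\mu.
\]
Both infima are limits, and $\lambda^+(\mu)$ is the integrated sum of the positive Lyapunov exponents. For ergodic $\mu$, Kingman's theorem gives $\lambda^+(\mu)=\max_{0\leq k\leq d}\lambda_k(\mu)$.

\subsection{Consequences of the nondegeneracy}

Let $m_n:=\nu^n\otimes\vol$. We call $(w,x)\in U^n\times M$ \emph{regular} if $f_{w_t}$ is differentiable at $x_t$ with invertible derivative for all $t<n$. In this case, $\rmD\varphi_{n,w}(x)$ is the derivative of $\varphi_{n,w}$ at $x$.

\begin{lemma}\label{lem_basic}
\begin{enumerate}
\item[(a)] There is $C_1\geq1$ such that $\int g(f_v(x))\rmd\nu(v)\leq C_1\int g\rmd\vol$ for all $x\in M$ and all Borel $g\geq0$.
\item[(b)] For every $s\in(0,d)$ there is $K_s\geq1$ such that for all $n$ and $x\neq y$,
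\[
  \int\rho(\varphi_{n,w}(x),\varphi_{n,w}(y))^{-s}\rmd\nu^n(w)\leq K_s^n\rho(x,y)^{-s}.
\]
\item[(c)] $m_n$-almost every pair is regular.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Apply (A2) with a point $y$ whose distance from $x$ is at least half the diameter of $M$.

(b) Let $r=\rho(x,y)$ and apply (A2) to $g=\rho^{-s}\mathbf{1}_{\{\rho\leq Lr\}}$, whose integral is at most a constant times $r^{d-s}$. By (A1), this proves the case $n=1$. The general case follows by induction.

(c) By (a), the law of $(w_t,x_t)$ under $m_n$ is at most $C_1m_1$, so we may take $n=1$. By the theorems of Rademacher and Fubini, for almost every $x$ the map $f_v$ is differentiable at $x$ for $\nu$-almost all $v$. Fix such an $x$, a number $s\in(d-1,d)$ and a unit vector $e\in T_xM$. Applying (b) to $y=\exp_x(te)$ and letting $t\downarrow0$, Fatou's lemma gives $\int|\rmD f_v(x)e|^{-s}\rmd\nu(v)\leq K_s$. Hence $e\mapsto|\rmD f_v(x)e|^{-s}$ is integrable over the unit sphere for almost all $v$. If $A$ is singular and $e_0$ is a unit vector in its kernel, then $|Ae|\leq\|A\||e-e_0|$, so $|Ae|^{-s}$ is not integrable because $s>d-1$.
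\end{proof}

One step of noise decouples consecutive pieces of a trajectory up to a constant.

\begin{lemma}\label{lem_decoupling}
Let $g\geq0$ be a Borel function on $U^N\times M$, and let $0\leq t_1<\dots<t_p$ satisfy $t_{i+1}-t_i\geq N+1$. Then
\[
  \int\prod_{i=1}^pg(u_{[t_i;t_i+N)},x_{t_i})\rmd(P\otimes\vol)\leq\Bigl(C_1\int g\rmd m_N\Bigr)^p.
\]
\end{lemma}

\begin{proof}
If $t_p\geq1$, only the last factor depends on $u_{t_p-1},\dots,u_{t_p+N-1}$. By Lemma \ref{lem_basic}(a), its integral over these variables is at most $C_1\int g\rmd m_N$. Now proceed by induction. A factor with $t_1=0$ has integral $\int g\rmd m_N$.
\end{proof}

\subsection{The information rate}

For a probability measure $\mu$ on $\UC\times M$ with marginal $P$, let $\mu_n$ be the law of $(u_{[0;n)},x_0)$; in particular, $\mu_0$ is the law of $x_0$. We put
\[
  I_n(\mu):=I_\mu(x_0;u_{[0;n)})=D(\mu_n\|\nu^n\otimes\mu_0),\qquad D_n(\mu):=D(\mu_n\|m_n).
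\]
The chain rule gives $D_n=I_n+D_0$.

\begin{definition}
The \emph{information rate} of $\mu\in\MC$ is $R(\mu):=\sup_{n\geq1}I_n(\mu)/n$.
\end{definition}

\begin{lemma}\label{lem_rate}
The function $R$ is lower semicontinuous on $\MC$, and $R(\mu)=\lim_nI_n(\mu)/n$. It vanishes if and only if $\mu=P\otimes\mu_0$.
\end{lemma}

\begin{proof}
Each $I_n$ is lower semicontinuous by (I2), and so is the supremum. The blocks $w=u_{[0;n)}$ and $w'=u_{[n;n+l)}$ are independent, and $x_n$ is a function of $(x_0,w)$. Therefore,
\[
  I_{n+l}=I(x_0;w)+I(x_0,w;w')\geq I_n+I(x_n;w')=I_n+I_l,
\]
so the supremum is a limit. Finally, all $I_n$ vanish exactly when $x_0$ and $u$ are independent.
\end{proof}

\section{The gap between instability and entropy}\label{sec_gap}

\subsection{A first estimate on the information rate}\label{subsec_upper}

For $\ep\in(0,1]$, let $\AC_\ep$ be the Voronoi partition of a maximal $\ep$-separated subset of $M$, with ties broken by a fixed order. Each element contains an open ball of radius $\ep/2$ and has diameter at most $2\ep$. For a map $F:M\to M$, let $\kappa_\ep(F,x)$ be the number of elements of $\AC_\ep$ that meet $F(\AC_\ep(x))$.

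\begin{proposition}\label{prop_upper}
Put $C_2:=d\log L+\log C_1$. Every $\mu\in\MC$ satisfies:
\begin{enumerate}
\item[(a)] $R(\mu)\leq d\log L$ and $D_0(\mu)\leq C_2$. Consequently, $D_n(\mu)\leq nd\log L+C_2$, $\mu_n\ll m_n$ and $R(\mu)=\lim_nD_n(\mu)/n$.
\item[(b)] $h(\mu)+R(\mu)\leq\lambda^+(\mu)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1:} Fix $N\geq1$ and put $a_j:=\AC_\ep(x_{jN})$, $w_j:=u_{[jN;(j+1)N)}$ and $H_j:=H(a_0,\dots,a_j\,|\,w_0,\dots,w_{j-1})$. The chain rule gives
\[
  H_{j+1}=H_j-I(a_0,\dots,a_j;w_j\,|\,w_0,\dots,w_{j-1})+H(a_{j+1}\,|\,a_0,\dots,a_j,w_0,\dots,w_j).
\]
Since $w_j$ is independent of the earlier blocks, the conditional mutual information equals $I(a_0,\dots,a_j,w_0,\dots,w_{j-1};w_j)$. This is at least $I(a_j;w_j)=I(a_0;w_0)$. The last term is at most $H(a_1|a_0,w_0)\leq\int\log\kappa_\ep(\varphi_{N,w},x)\rmd\mu_N$. As $H(a_0,\dots,a_p|u)\leq H_p$, we obtain
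\[
  \limsup_{p\to\infty}\frac1pH(a_0,\dots,a_p\,|\,u)+I(a_0;w_0)\leq\int\log\kappa_\ep(\varphi_{N,w},x)\rmd\mu_N.
\]
As $\ep\downarrow0$, the center of the cell $a_0$ converges to $x_0$, so $\liminf I(a_0;w_0)\geq I_N(\mu)$ by (I2). Together with Lemma \ref{lem_entropy}(b), this yields
\begin{equation}\label{eq_balance}
  Nh(\mu)+I_N(\mu)\leq\limsup_{\ep\downarrow0}\int\log\kappa_\ep(\varphi_{N,w},x)\rmd\mu_N.
\end{equation}

\emph{Step 2:} By Lemma \ref{lem_counting}, $\kappa_\ep(\varphi_{N,w},x)\leq cL^{Nd}$ with a constant $c$ depending only on $M$. Dividing \eqref{eq_balance} by $N$ and letting $N\to\infty$ gives $R(\mu)\leq d\log L$. The map $(v,x)\mapsto f_v(x)$ sends $\mu_1$ to $\mu_0$, and it sends $\nu\otimes\mu_0$ to a measure $\beta\leq C_1\vol$. By (I2),
\[
  D_0(\mu)\leq D(\mu_0\|\beta)+\log C_1\leq I_1(\mu)+\log C_1\leq C_2.
\]
This proves (a).

\emph{Step 3:} By (a) and Lemma \ref{lem_basic}(c), $\mu_N$-almost every pair is regular. By Lemma \ref{lem_counting} and Fatou's lemma for uniformly bounded functions, the right-hand side of \eqref{eq_balance} is at most $\log c+\int\log J^+(\rmD\varphi_{N,w}(x))\rmd\mu_N$. Divide by $N$ and let $N\to\infty$.
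\end{proof}

\subsection{A volume lemma without hyperbolicity}\label{subsec_volume}

Assumption (A2) describes trajectories whose initial state is independent of the noise. The trajectories seen by a measure with $R(\mu)>0$ are exponentially rare among these. We compensate for this by weighting each block of $N$ steps with the density of $\mu_N$, leaving one step between consecutive blocks for the use of (A2).

Fix $\mu\in\MC$, $N\geq1$, a non-integer $s\in(0,d)$, and $\delta>0$ with $L\delta$ smaller than the injectivity radius. Let $G_\delta\subset U^N\times M$ be the Borel set of regular pairs $(w,x)$ such that
\[
  \rho(\varphi_{N,w}(x),\varphi_{N,w}(\exp_xe))\geq\tfrac12|\rmD\varphi_{N,w}(x)e|\quad\text{for all }e\in T_xM,\ |e|\leq L\delta.
\]
As $\delta\downarrow0$, these sets increase to the set of all regular pairs. Hence $\mu_N(G_\delta)\to1$. With a Borel version $p_N$ of the density $\mathrm{d}\mu_N/\mathrm{d}m_N$, define
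\[
  V(w,x):=\begin{cases}p_N(w,x)\,J_s(\rmD\varphi_{N,w}(x))&\text{if }(w,x)\in G_\delta,\\ K_s^{-N}&\text{otherwise.}\end{cases}
\]

\begin{lemma}\label{lem_block}
There is $\Gamma_s$, independent of $\mu$, $N$ and $\delta$, such that $0<\rho(x,y)\leq\delta$ implies
\[
  \iint\frac{V(w,f_v(x))}{\rho\bigl(\varphi_{N,w}(f_v(x)),\varphi_{N,w}(f_v(y))\bigr)^{s}}\rmd\nu(v)\rmd\nu^N(w)\leq\frac{\Gamma_s}{\rho(x,y)^{s}}.
\]
\end{lemma}

\begin{proof}
Let $r=\rho(x,y)$. By Lemma \ref{lem_basic}(b) with $n=N+1$, the part of the integral where $(w,f_v(x))\notin G_\delta$ is at most $K_sr^{-s}$. By (A1) and (A2), the other part is at most
\[
  \frac{C_0}{r^d}\int_{G_\delta}V(w,x')\int_{\rho(x',y')\leq Lr}\rho(\varphi_{N,w}(x'),\varphi_{N,w}(y'))^{-s}\rmd\vol(y')\rmd m_N(w,x').
\]
In the inner integral substitute $y'=\exp_{x'}e$; the Jacobian is uniformly bounded. The definition of $G_\delta$ and \eqref{eq_falconer} bound this integral by $c'r^{d-s}/J_s(\rmD\varphi_{N,w}(x'))$, where $c'$ depends only on $M$, $L$ and $s$. Since $\int p_N\rmd m_N=1$, we can take $\Gamma_s:=K_s+C_0c'$.
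\end{proof}

\begin{theorem}\label{thm_volume}
For every $\mu\in\MC$ and $0\leq k\leq d$,
\[
  \lim_{\delta\downarrow0}\liminf_{n\to\infty}-\frac1n\int\log\vol(B^{u,n}_\delta(x))\rmd\mu(u,x)\geq\lambda_k(\mu).
\]
\end{theorem}

\begin{proof}
Write $b_n(\delta):=-\int\log\vol(B^{u,n}_\delta(x))\rmd\mu$. This number is non-negative, and it is finite because the Bowen-ball contains the ball of radius $\delta L^{-n}$ around $x$. It is non-decreasing in $n$ and non-increasing in $\delta$. We may assume that $\lambda_k(\mu)>0$, so that $k\geq1$. Fix $s\in(k-1,k)$ and $N\geq1$.

\emph{Step 1:} We estimate the mean of $\log V$. The matrix $A=\rmD\varphi_{N,w}(x)$ satisfies
\[
  L^{-N(k-s)}J_k(A)\leq J_s(A)\leq L^{Nd}.
\]
Hence $\log J_s(A)$ is $\mu_N$-integrable, with integral at least $N\lambda_k(\mu)-N(k-s)\log L$. The function $\log p_N$ is $\mu_N$-integrable with integral $D_N(\mu)$. Since $\mu_N(G_\delta)\to1$, all sufficiently small $\delta$ satisfy
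\begin{equation}\label{eq_meanV}
  \int\log V\rmd\mu_N\geq D_N(\mu)+N\lambda_k(\mu)-N(k-s)\log L-1.
\end{equation}

\emph{Step 2:} We iterate Lemma \ref{lem_block}. Let $t_j:=j(N+1)$ and $n:=t_p$, and define
\[
  V_p(u,x):=\prod_{j=0}^{p-1}V\bigl(u_{[t_j+1;t_{j+1})},x_{t_j+1}\bigr).
\]
For $y\neq x$, let $y_t:=\varphi_{t,u}(y)$. By Lemma \ref{lem_basic}(b), $y_t\neq x_t$ for all $t$, $P$-almost surely. We integrate over the variables $u_{[t_j;t_{j+1})}$ in the order $j=p-1,\dots,0$, each time applying Lemma \ref{lem_block} to the pair $(x_{t_j},y_{t_j})$. This gives
\[
  \int V_p(u,x)\,\rho(x_n,y_n)^{-s}\prod_{j=0}^{p-1}\mathbf{1}_{\{\rho(x_{t_j},y_{t_j})\leq\delta\}}\rmd P(u)\leq\Gamma_s^p\,\rho(x,y)^{-s}.
\]
We have $\rho(x_n,y_n)^{-s}\geq1$, and the product of indicators equals $1$ for $y\in B^{u,n}_\delta(x)$. Integration over $x$ and $y$ therefore yields
\begin{equation}\label{eq_weighted}
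  \int V_p(u,x)\,\vol(B^{u,n}_\delta(x))\rmd m_n\leq\Gamma_s^p\,E_s,\qquad E_s:=\int\rho^{-s}\rmd(\vol\otimes\vol)<\infty.
\end{equation}

\emph{Step 3:} We pass from $m_n$ to $\mu_n$. Apply (I1) to the integrand in \eqref{eq_weighted}. By the invariance of $\mu$,
\[
  p\int\log V\rmd\mu_N-b_n(\delta)\leq D_n(\mu)+p\log\Gamma_s+\log E_s.
\]
Divide by $n=p(N+1)$ and let $p\to\infty$. Using $D_n(\mu)/n\to R(\mu)$, the monotonicity of $b_n(\delta)$ in $n$ and \eqref{eq_meanV}, we find
\[
  \lim_{\delta\downarrow0}\liminf_{n\to\infty}\frac{b_n(\delta)}n\geq\frac{D_N(\mu)+N\lambda_k(\mu)-N(k-s)\log L-1-\log\Gamma_s}{N+1}-R(\mu).
\]
As $N\to\infty$, the term $D_N(\mu)/(N+1)$ cancels the finite number $R(\mu)$, and the right-hand side tends to $\lambda_k(\mu)-(k-s)\log L$. Finally, let $s\uparrow k$.
\end{proof}

\subsection{The converse estimate}\label{subsec_converse}

\begin{theorem}\label{thm_identity}
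Under (A1) and (A2), every $\mu\in\MC$ satisfies $\lambda^+(\mu)-h(\mu)=R(\mu)$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop_upper}, it remains to show $h(\mu)+R(\mu)\geq\lambda^+(\mu)$.

\emph{Step 1:} Let $\mu$ be ergodic, and let $\AC$ be a finite Borel partition into sets of diameter at most $\delta$. For $w\in U^n$, let $\mu^w$ be the conditional law of $x_0$ given $u_{[0;n)}=w$, and put $\AC^w:=\bigvee_{t<n}\varphi_{t,w}^{-1}\AC$. Then $\AC^w(x)\subset B^{u,n}_\delta(x)$. By the chain rule and (I2),
\begin{align*}
  D_n(\mu)&=\int D(\mu^w\|\vol)\rmd\nu^n(w)\geq\int\sum_{A\in\AC^w}\mu^w(A)\log\frac{\mu^w(A)}{\vol(A)}\rmd\nu^n(w)\\
  &\geq-H\bigl(\AC(x_0),\dots,\AC(x_{n-1})\,\big|\,u_{[0;n)}\bigr)-\int\log\vol(B^{u,n}_\delta(x))\rmd\mu.
\end{align*}
Divide by $n$, let $n\to\infty$ and then $\delta\downarrow0$. Lemma \ref{lem_entropy}(a) and Theorem \ref{thm_volume} give $R(\mu)\geq\lambda_k(\mu)-h(\mu)$ for every $k$. The assertion follows from $\lambda^+(\mu)=\max_k\lambda_k(\mu)$.

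\emph{Step 2:} Let $\mu=\int\mu'\rmd\tau(\mu')$ be the ergodic decomposition of an arbitrary $\mu\in\MC$. Both $h(\mu)$ and $\lambda^+(\mu)$ are the $\tau$-averages of their values on the components. So it suffices to prove $R(\mu)\geq\int R\rmd\tau$.

Suppose that $\mu=\sum_i\alpha_i\mu^i$ is a finite convex combination in $\MC$. The density of $\mu_n$ is at least $\alpha_i$ times that of $\mu^i_n$, so $D_n(\mu)\geq\sum_i\alpha_iD_n(\mu^i)+\sum_i\alpha_i\log\alpha_i$. Hence $R(\mu)\geq\sum_i\alpha_iR(\mu^i)$. Now metrize $\MC$ with convex balls, partition it into finitely many Borel sets of diameter at most $1/j$, and move the $\tau$-mass of each set to its barycenter. The resulting finitely supported measures $\tau_j$ have barycenter $\mu$ and converge to $\tau$. Since $R$ is lower semicontinuous,
\[
  \int R\rmd\tau\leq\liminf_{j\to\infty}\int R\rmd\tau_j\leq R(\mu).
\]
This completes the proof.
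\end{proof}

\subsection{Optimal measures}\label{subsec_optimal}

\begin{corollary}\label{cor_optimal}
Under (A1) and (A2), the following statements hold:
\begin{enumerate}
\item[(a)] The functions $h$, $\lambda^+$ and $h-\lambda^+$ are upper semicontinuous on $\MC$.
\item[(b)] For every continuous $\psi:\UC\times M\to\R$, the function $h(\mu)+\int\psi\rmd\mu$ attains its maximum at an ergodic measure. In particular, $h(\mu)=h_{\tp}$ for some ergodic $\mu\in\MC$.
\item[(c)] If $\mu^j\to\mu$ in $\MC$ and $h(\mu^j)\to h(\mu)$, then $\lambda^+(\mu^j)\to\lambda^+(\mu)$.
\item[(d)] Pesin's formula $h(\mu)=\lambda^+(\mu)$ holds if and only if $\mu=P\otimes\mu_0$ for a stationary measure $\mu_0$.
\end{enumerate}
\end{corollary}

\begin{proof}
The Borel function $\log J^+(\rmD\varphi_{n,w}(x))$ is bounded, and $D_n$ is bounded on $\MC$. By (I3), the integral of this function depends continuously on $\mu\in\MC$. Hence $\lambda^+$ is an infimum of continuous functions, so it is upper semicontinuous. By Theorem \ref{thm_identity} and Lemma \ref{lem_rate}, so are $h-\lambda^+=-R$ and $h=\lambda^+-R$. This proves (a). Statement (b) follows from compactness, ergodic decomposition and \eqref{eq_vp}. In (c), we have $\liminf\lambda^+(\mu^j)=h(\mu)+\liminf R(\mu^j)\geq\lambda^+(\mu)$, and (a) bounds the upper limit. Statement (d) follows from the last assertion of Lemma \ref{lem_rate}, since $P\otimes\mu_0$ is invariant exactly when $\mu_0$ is stationary.
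\end{proof}

\section{Volume growth and homology}\label{sec_homology}

We put
\[
  Z_n(u):=\int_MJ^+(\rmD\varphi_{n,u}(x))\rmd\vol(x)\in[1,L^{nd}],\qquad z_n:=\int\log Z_n\rmd P.
\]

\begin{theorem}\label{thm_growth}
Under (A1) and (A2),
\[
  \lim_{n\to\infty}\frac1n\log Z_n(u)=h_{\tp}\quad\text{for $P$-almost all }u\in\UC.
\]
\end{theorem}

\begin{proof}
\emph{Step 1:} We show that $\limsup z_n/n\leq h_{\tp}$. Write $g_n:=\log J^+(\rmD\varphi_{n,u}(x))$. Let $\eta^n$ be the probability measure with density $e^{g_n}/Z_n$ with respect to $P\otimes\vol$, and let $\mu^n:=\frac1n\sum_{t<n}\Phi^t_*\eta^n$. Both measures have marginal $P$. By definition,
\begin{equation}\label{eq_free}
  z_n=\int g_n\rmd\eta^n-\Delta_n,\qquad\Delta_n:=D(\eta^n\|P\otimes\vol)\leq nd\log L.
\end{equation}
Fix $N$ and a bounded Borel function $g$ on $U^N\times M$. If $T\subset[0;n)$ is a residue class modulo $N+1$, then (I1) and Lemma \ref{lem_decoupling} give
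\[
  \sum_{t\in T}\int g(u_{[t;t+N)},x_t)\rmd\eta^n\leq\Delta_n+|T|\log\Bigl(C_1\int e^g\rmd m_N\Bigr).
\]
Sum over the $N+1$ classes, divide by $n$ and take the supremum over $g$ as in (I1). We obtain
\begin{equation}\label{eq_DN}
  D_N(\mu^n)\leq(N+1)\frac{\Delta_n}n+\log C_1.
\end{equation}
In particular, $D_N(\mu^n)$ is bounded in $n$. Next, cut $[0;n)$ into blocks of length $N$ and two shorter end pieces, and average over the $N$ possible offsets. As $(g_n)$ is subadditive and $0\leq g_l\leq ld\log L$,
\begin{equation}\label{eq_sub}
  \frac1n\int g_n\rmd\eta^n\leq\frac1N\int g_N\rmd\mu^n+\frac{2Nd\log L}n.
\end{equation}
Choose a subsequence along which $z_n/n$ tends to its upper limit and $\mu^n$ converges to a measure $\mu$. Then $\mu\in\MC$, because $\Phi$ is continuous. Insert \eqref{eq_DN} and \eqref{eq_sub} into \eqref{eq_free}, and pass to the limit with (I2) and (I3):
\[
  \limsup_{n\to\infty}\frac{z_n}n\leq\frac1N\int g_N\rmd\mu-\frac{D_N(\mu)-\log C_1}{N+1}.
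\]
As $N\to\infty$, the right-hand side tends to $\lambda^+(\mu)-R(\mu)$. By Theorem \ref{thm_identity}, this equals $h(\mu)\leq h_{\tp}$.

\emph{Step 2:} We prove the almost sure upper bound. Fix $N$ and put $p:=\lfloor n/(N+1)\rfloor$ and $t_j:=j(N+1)$. At most $p+N$ times in $[0;n)$ lie outside the blocks $[t_j;t_j+N)$, $j<p$. Submultiplicativity and Lemma \ref{lem_decoupling}, applied to $e^{g_N}/Z_N$, give
\[
  \int\frac{Z_n(u)}{\prod_{j<p}Z_N(\theta^{t_j}u)}\rmd P(u)\leq L^{d(p+N)}C_1^p.
\]
By Markov's inequality and the Borel--Cantelli lemma, almost surely the integrand exceeds $n^2$ times this bound for only finitely many $n$. The law of large numbers then gives
\[
  \limsup_{n\to\infty}\frac1n\log Z_n(u)\leq\frac{z_N+\log(C_1L^d)}{N+1}\quad\text{almost surely.}
\]
Now let $N\to\infty$ and use Step 1.

\emph{Step 3:} We prove the almost sure lower bound. By Corollary \ref{cor_optimal}, there is an ergodic $\mu\in\MC$ with $h(\mu)=h_{\tp}$. Let $p_n=\mathrm{d}\mu_n/\mathrm{d}m_n$. We use Barron's theorem \cite[Thm.~1]{Barron}: if the first $n$ terms of a stationary ergodic process on a standard Borel space have density $p_n$ with respect to the law of a time-homogeneous Markov chain, for every $n$, then $\frac1n\log p_n$ converges almost surely to the relative entropy rate. We apply this to the process $(u_t,x_t)$ under $\mu$, the Markov chain being the same process under $P\otimes\vol$. It gives $\frac1n\log p_n\to R(\mu)$. By Kingman's theorem and Theorem \ref{thm_identity},
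\[
  \frac1n(g_n-\log p_n)\to h_{\tp}\quad\mu\text{-almost surely.}
\]
Thus, for $\gamma>0$, the indicators of the sets $Y_n:=\{e^{g_n}\geq e^{n(h_{\tp}-\gamma)}p_n\}$ tend to $1$, $\mu$-almost surely. Moreover,
\[
  Z_n(u)\geq e^{n(h_{\tp}-\gamma)}\int\mathbf{1}_{Y_n}p_n\rmd\vol=e^{n(h_{\tp}-\gamma)}\mu\bigl(Y_n\,\big|\,u_{[0;n)}\bigr).
\]
By dominated convergence for conditional expectations along an increasing sequence of $\sigma$-algebras, the last factor tends to $1$ almost surely. Since $\gamma$ is arbitrary, the proof is complete.
\end{proof}

The induced map $(f_v)_*$ on $H_*(M;\R)$ is locally constant in $v$. By Kingman's theorem, the limit
\[
  h_{\mathrm{hom}}:=\lim_{n\to\infty}\frac1n\log\|(\varphi_{n,u})_*\|
\]
exists and is constant almost surely. We can now prove the entropy conjecture for random maps.

\begin{theorem}\label{thm_shub}
Under (A1) and (A2), $h_{\tp}\geq h_{\mathrm{hom}}$. In particular, if all maps $f_v$ are homotopic to a map $f$, then $h_{\tp}\geq\log\mathrm{sp}(f_*)$.
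\end{theorem}

\begin{proof}
By Lemma \ref{lem_basic}(c), for almost every $u$ the cocycle $\rmD\varphi_{n,u}$ agrees almost everywhere with the derivative of $\varphi_{n,u}$. Hence Lemma \ref{lem_homology} gives $\|(\varphi_{n,u})_*\|\leq cZ_n(u)$, and Theorem \ref{thm_growth} applies. In the homotopic case, $(\varphi_{n,u})_*=f_*^n$, so $h_{\mathrm{hom}}=\log\mathrm{sp}(f_*)$.
\end{proof}

\section{An example built on affine perturbations}\label{sec_example}

{\bf Proof of Theorem \ref{thm_intro}:} By Theorem \ref{thm_shub} and Corollary \ref{cor_optimal}, it suffices to check (A1), (A2) and that the maps are homotopic to $f$. Let $T$ be a compact tubular neighborhood of $M$, and take $\ep$ so small that all points $f(x)+b+Bx$ lie in $T$. Then (A1) holds, and scaling $(b,B)$ gives the homotopy.

In what follows, $c$ denotes constants depending only on $M$ and $\ep$. The fibers of $\pi:T\to M$ are flat disks of dimension $q-d$. Hence, for every ball $Q\subset\R^q$ of radius $t$ and every Borel $g\geq0$,
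\begin{equation}\label{eq_coarea}
  \int_{Q\cap T}g(\pi(z))\rmd z\leq c\,t^{q-d}\int g\rmd\vol.
\end{equation}
Let $x\neq y$, $r:=|y-x|$ and $e:=(y-x)/r$. Put $a:=b+Bx$ and $z:=Be$. The density of $z$ is bounded, supported in $\{|z|\leq\ep\}$, and independent of $e$ by rotation invariance. Given $B$, the vector $a$ is uniformly distributed in a ball of radius $\ep$. So $(a,z)$ has density at most $c$. The images of $x$ and $y$ are
\[
  \pi(f(x)+a)\quad\text{and}\quad\pi(f(y)+a+rz).
\]
Integrate a Borel function $g\geq0$ of this pair first over $z$, using \eqref{eq_coarea} with $t=\ep r$, and then over $a$, using \eqref{eq_coarea} with a ball containing $T$. The result is at most $c\,r^{-q}r^{q-d}\int g\rmd(\vol\otimes\vol)$. Since $r$ is comparable to $\rho(x,y)$, this is (A2). \hspace*{\fill}$\Box$

\medskip
If $f$ is a $C^r$ diffeomorphism, $r\geq1$, then so are the perturbed maps for small $\ep$, and they tend to $f$ in the $C^r$ topology.

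For a concrete case, consider the Lipschitz map $f(z)=z^2/(2|z|)$ of the Riemann sphere, with $0$ and $\infty$ fixed. It has degree $2$, but its nonwandering set is $\{0,\infty\}$, so its entropy is zero. By Theorem \ref{thm_intro}, the perturbed system has entropy at least $\log2$ at every small positive noise level. The same conclusion applies to the $C^1$ map announced in \cite{OpenAI}, which has zero entropy and the eigenvalue $2$ on homology.

On the other hand, consider the maps $f_v(z)=vf(z)$ with $v$ uniformly distributed in $\{|v-1|\leq1/2\}\subset\mathbb{C}$. They satisfy (A1), and the transition probabilities are absolutely continuous at all points except $0$ and $\infty$. Since $|f_v(z)|\leq\frac34|z|$, every invariant measure is carried by $\UC\times\{0,\infty\}$. Hence $h_{\tp}=0<\log2=h_{\mathrm{hom}}$, and (A2) cannot be omitted from Theorem \ref{thm_shub}.

\section{Open questions}\label{sec_open}

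\begin{itemize}
\item For Lipschitz or $C^1$ maps, can (A2) be replaced by the one-point bound of Lemma \ref{lem_basic}(a)?
\item Does the inequality in Theorem \ref{thm_intro} hold for every continuous map $f$?
\item Under (A1) and (A2), does $h_{\tp}>0$ imply that there are only finitely many ergodic measures of maximal entropy?
\item Does the entropy of the perturbed system in Theorem \ref{thm_intro} converge as $\ep\downarrow0$, and for which $f$ is the limit $h_{\tp}(f)$?
\end{itemize}

\appendix
\section{Some auxiliary results}

\begin{lemma}\label{lem_entropy}
Let $\mu\in\MC$.
\begin{enumerate}
\item[(a)] For every finite Borel partition $\AC$,
\[
  \limsup_{n\to\infty}\frac1nH\bigl(\AC(x_0),\dots,\AC(x_{n-1})\,\big|\,u_{[0;n)}\bigr)\leq h(\mu).
\]
\item[(b)] For $N\geq1$ and $a_j=\AC_\ep(x_{jN})$,
\[
  \liminf_{\ep\downarrow0}\liminf_{p\to\infty}\frac1pH(a_0,\dots,a_p\,|\,u)\geq Nh(\mu).
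\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Fix $l\leq l'$ and cut $[0;n)$ into blocks of length $l$. By invariance, the entropy in question is at most
\[
  \frac nlH\bigl(\AC(x_0),\dots,\AC(x_{l-1})\,\big|\,u_{[0;l')}\bigr)+(l+l')\log|\AC|.
\]
Divide by $n$ and let $n\to\infty$. Then let $l'\to\infty$, using martingale convergence, and finally $l\to\infty$.

(b) For a finite Borel partition $\BC$, put $b_j:=(\BC(x_t))_{jN\leq t<(j+1)N}$. By invariance,
\[
  H(b_0,\dots,b_p\,|\,u)\leq H(a_0,\dots,a_p\,|\,u)+(p+1)H(b_0\,|\,a_0,u).
\]
For fixed $u$, the variable $b_0$ defines a finite Borel partition of $M$. For any Borel probability measure, the conditional entropy of such a partition given $\AC_\ep$ tends to zero as $\ep\downarrow0$, as one sees by approximating its elements from inside by compact sets. By dominated convergence, $H(b_0|a_0,u)\to0$. Divide by $p$, pass to the limits and take the supremum over $\BC$.
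\end{proof}

\begin{lemma}\label{lem_counting}
There is $c=c(M)$ such that $\kappa_\ep(F,x)\leq c\Lambda^d$ for every map $F:M\to M$ with Lipschitz constant $\Lambda\geq1$. If $F$ is differentiable at $x$, then $\limsup_{\ep\downarrow0}\kappa_\ep(F,x)\leq cJ^+(\rmD F(x))$.
\end{lemma}

\begin{proof}
Each counted element has volume at least a constant times $\ep^d$, and it lies within distance $2\ep$ of the image of the closed $2\ep$-ball around $x$. So it lies in the ball of radius $2\ep(\Lambda+1)$ around $F(x)$. At a point of differentiability and for small $\ep$, it also lies in the image under $\exp_{F(x)}$ of a fixed box with half-sides $(2\sigma_i+3)\ep$, where the $\sigma_i$ are the singular values of $\rmD F(x)$. Comparing volumes gives both bounds.
\end{proof}

\begin{lemma}\label{lem_homology}
Fix a norm on $H_*(M;\R)$. There is a constant $c$ such that $\|F_*\|\leq c\int J^+(\rmD F)\rmd\vol$ for every Lipschitz map $F:M\to M$.
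\end{lemma}

\begin{proof}
By duality, we may consider cohomology. Let $(\omega_i)$ be an $L^2$-orthonormal basis of the harmonic $k$-forms. For smooth $F$, the matrix of $F^*$ on $H^k(M;\R)$ has the entries $\int\langle F^*\omega_i,\omega_j\rangle\rmd\vol$. They are bounded by a constant times $\int J_k(\rmD F)\rmd\vol$. For Lipschitz $F$, embed $M$ in a Euclidean space, mollify $F$ and project back to $M$. This gives smooth maps that converge uniformly to $F$, with uniformly bounded derivatives converging almost everywhere. They are eventually homotopic to $F$, so dominated convergence proves the estimate.
\end{proof}

\end{document}
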